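\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\renewcommand{\paragraph}[1]{\smallskip\noindent\emph{#1.}\;\,}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\EE}{\mathbf E}
\newcommand{\eps}{\varepsilon}
\newcommand{\cc}{\mathfrak c}
\newcommand{\Ball}{\mathcal B}
\newcommand{\GG}{\mathcal G}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title{\sc Confluence of Geodesics\\ in Liouville Quantum Gravity\\ of Arbitrary Dimension}
\author{Claude}
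\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section*{Introduction}

Riemannian geodesics which leave a point in different directions separate at once. In Liouville Quantum Gravity (LQG) on a surface, all geodesics from a typical point to the complement of a given neighborhood share an initial segment. This \emph{confluence} was found by Le Gall \cite{LG} for the Brownian map and proved by Gwynne and Miller \cite{GM20} for the LQG metric. It was a key input to the first proof of uniqueness of that metric \cite{GM21}, and much of the theory of its geodesics and balls rests on it. The known proofs are planar: they order geodesics from left to right and trap them between their neighbors.

Dello Schiavo, Herry, Kopfer and Sturm \cite{DHKS} laid the foundations of LQG in higher dimension by constructing its field, its volume measure and its conformally covariant operators. The distance was supplied, as a subsequential limit, by Ding, Gwynne and Zhuang \cite{DGZ} and by Contreras Hip and Zhuang \cite{CZ}. In dimension $n\ge3$ two curves can pass each other without meeting, and to our knowledge no form of confluence has been established there. We prove that it holds in every dimension and in the whole subcritical range.

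\paragraph{\bf Liouville Quantum Gravity metrics}
Let $h$ be a Gaussian field in dimension $n\ge2$ with covariance $\log\frac1{|x-y|}$ up to a smooth term. For $\xi>0$, the associated distance is formally
\[
D(x,y)=\inf_{P\colon x\to y}\int_P e^{\xi h}\,|dz| .
\]
We work with an arbitrary \emph{weak LQG metric} (Dfn.~\ref{d:weak}), that is, a length metric which is local, obeys Weyl scaling, and is translation invariant and tight across scales. The subsequential limits mentioned above are of this kind. Neither uniqueness nor exact scale invariance of the metric is used.

\paragraph{\bf Confluence at typical points}
Call $x$ a \emph{confluence point} if for every $R>0$ there is $r\in(0,R)$ such that
\begin{enumerate}[$(a)$]
\item all geodesics from $B(x,r)$ to the complement of $B(x,R)$ contain a common non-trivial segment, and
\item all geodesics from $x$ to the complement of $B(x,R)$ have a common non-trivial initial segment.
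\end{enumerate}
We prove (Thm.~\ref{t:confluence}) that, for every $n\ge2$, each fixed point of $\R^n$ is almost surely a confluence point. The same holds for the co-polyharmonic Gaussian field of \cite{DHKS} in conformal charts of admissible manifolds. There, moreover, almost every point with respect to the LQG measure $\mu_g^{\gamma h}$ is a confluence point, for every $|\gamma|<\sqrt{2n}$ (Thm.~\ref{t:manifold}). Consequently the interiors of all geodesics together carry no LQG mass, and the difference of two distance functions is locally constant around almost every point (Cor.~\ref{c:frame}).

\paragraph{\bf Merging of nearby geodesics}
These results follow from a quantitative rigidity statement on $\R^n$ and on flat tori (Thm.~\ref{t:merging}). Let $P$ be the geodesic between two fixed sets, and let $Q$ be any path between them which is longer by at most $\eps$. If $Q$ is a geodesic during a time interval $[a,b]$, then, for small $\eps$ and away from the two sets,
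\[
Q([a,b])\ \supset\ P([a+\eps^\chi,\,b-\eps^\chi])
\]
with a deterministic exponent $\chi>0$. Thus a geodesic whose endpoints are close to those of $P$ coincides with $P$ except near its ends.

\paragraph{\bf Infinite geodesics}
On $\R^n$ the same argument works at large scales. Almost surely there is no bi-infinite geodesic, and any two geodesic rays coalesce (Thm.~\ref{t:confluence}).

\paragraph{\bf Surgery in place of planarity}
The main step shows that $Q$ comes within distance $\eps/10$ of $P$ near both ends of $[a,b]$. Splicing the two paths then halves the excess length, and iteration produces exact intersections.

Suppose that $Q$ does not come so close. We choose one of nearly $\eps^{-1}$ places along $P$ and halve the metric on a thin double cone around $P$. This is a Cameron--Martin shift of the field whose cost is a small power of $\eps^{-1}$. Afterwards, nearly shortest paths which are geodesics near the cone must pass through its apex. No distant cone can have this property as well, since it would already have forced $P$ and $Q$ together. The place of the surgery can therefore be read off from its result. Each bad configuration thus has nearly $\eps^{-1}$ images of comparable likelihood, with little overlap, and so bad configurations are rare.

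Two estimates make the surgery possible. First, every path contains points around which the metric has bounded distortion at \emph{all} smaller scales (Lem.~\ref{l:tree}). Second, at most places a nearly shortest path cannot stray far from $P$ (Lem.~\ref{l:ties}).

\paragraph{\bf The two-dimensional case}
For $n=2$ we obtain a new proof of the one-point confluence theorem of \cite{GM20} and of related results in \cite{GPS}. More is known in the plane. Merging near a typical geodesic goes back to \cite{AKM} for the Brownian map, the supercritical metric is treated in \cite{DGc}, and \cite{BK} proves a strong form of confluence. We do not prove statements about arbitrary pairs of geodesics.

\paragraph{\bf Probabilistic context}
In lattice first passage percolation, coalescence theorems rely on planarity \cite{LN,DEP} or on unproved hypotheses \cite{Ale}. Local modification of the environment along a geodesic goes back to van den Berg and Kesten \cite{vdBK}. For LQG, bump functions are added to the field in \cite{GM20,GM21}, and a count of such modifications is the core of \cite{DGu}. Our count is inspired by the latter. Lemma~\ref{l:ties} is an estimate of Wegner type \cite{Weg}, and the union bound over embedded binary trees in Lemma~\ref{l:tree} is borrowed from dependent percolation \cite{Szn,Rath}. The double cone, the argument which locates it, and the iteration appear to be new.

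\paragraph{\bf Higher dimensional random geometry}
Liouville theory on spheres is constructed in \cite{Cer}. Diffusions in log-correlated media are studied in \cite{BG,ABK}. Support theorems, H\"older exponents and a KPZ relation for the metric are in \cite{CG,CZ}, and \cite{DGZ} contains a list of open problems. Our results concern metrics which are locally those of $\R^n$. We make no claim for manifolds that are not locally conformally flat.

\section{Log-correlated fields and their metrics}

Throughout, $n\ge2$. Until Section~\ref{s:confluence}, $M$ is either $\R^n$ or a flat torus. In the latter case we assume, after a dilation, that the injectivity radius exceeds $100$.

\subsection{Length metrics}

By a \emph{metric} on $M$ we mean a length metric which induces the usual topology. Paths of finite length are parametrized by arclength. A \emph{geodesic} is a path whose length is the distance between its endpoints. A geodesic \emph{from $X$ to $Y$}, for sets $X$ and $Y$, is a path from $X$ to $Y$ of length $d(X,Y)$. We write $d(\cdot,\cdot\,;U)$ for the internal metric of an open set $U$, $\Ball_d(z,r)$ for closed metric balls, and $B(z,r)$ for open Euclidean balls. For a continuous function $w>0$, the metric $w\cdot d$ gives a path the length $\int w\,ds$. The sets of metrics considered below are obtained from Borel sets by quantifying over paths, and are universally measurable.

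A pair of \emph{moduli} consists of non-decreasing functions $\omega_\pm\colon(0,1]\to(0,\infty)$ with $\omega_+(0+)=0$. The ball $B(z,\varrho)$ is \emph{round at level $\lambda$} for $d$ if
\begin{equation}\label{e:round}
d\big(u,\partial B(u,s\varrho)\big)\ge\omega_-(s)\lambda,\qquad
d\big(u,v;B(z,4\varrho)\big)\le\omega_+(s)\lambda
\end{equation}
for all $u\in\bar B(z,2\varrho)$, $s\in(0,1]$ and $v\in\bar B(u,s\varrho)$. This property depends only on the internal metric of $B(z,4\varrho)$. If $\omega_+(s')<\omega_-(s)$, then $u$ is joined to each point of $\bar B(u,s'\varrho)$ by a path of length less than $\omega_-(s)\lambda$, which must stay in $B(u,s\varrho)$. Spheres are connected, so chaining gives the following.
\begin{equation}\label{e:sphere}
\parbox{0.82\textwidth}{Any two points of a sphere contained in $\bar B(z,2\varrho)$ are joined within its $s\varrho$-neighborhood by a path of length at most $C(s,\omega_\pm)\,\lambda$.}
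\end{equation}

Put $L\coloneqq128$. For each dyadic $\varrho\le1$ fix a maximal $\varrho/10$-separated set $N_\varrho\subset M$. The balls $b=B(v,\varrho)$ with $v\in N_\varrho$ are called \emph{grid balls}, and $tb\coloneqq B(v,t\varrho)$. Fix a smooth function $\psi_0\colon\R^n\to[0,1]$ which is supported in $B(0,1)$ and equals $1$ on $B(0,\frac12)$. For a grid ball $b$ and a finite collection $\mathcal C$ of grid balls, set
\[
\psi_b\coloneqq\psi_0\Big(\frac{\cdot-v}{\varrho}\Big),\qquad
\psi_{\mathcal C}\coloneqq1-\prod_{b\in\mathcal C}(1-\psi_b).
\]

\subsection{The field}

The \emph{log-correlated Gaussian field} (LGF) on $\R^n$ is the centered Gaussian distribution, defined modulo constants, with covariance $\log\frac1{|x-y|}$; see \cite{DRSV}. On a torus we consider the field whose covariance is the inverse of $a_n(-\Delta)^{n/2}$ on functions of mean zero, where $a_n=2(4\pi)^{-n/2}/\Gamma(n/2)$. For even $n$ this is the co-polyharmonic Gaussian field of \cite{DHKS}.

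Let $\mathfrak K\ge0$ be smooth, radial and supported in $B(0,\frac18)$, with $\int\mathfrak K^2=1$. Given a white noise $W$ on $M\times(0,\infty)$, define independent smooth fields
\[
Z_k(z)\coloneqq\int_{2^{-k-1}}^{2^{-k}}\!\int_M\mathfrak K\Big(\frac{z-y}{s}\Big)s^{-\frac{n+1}2}\,W(dy,ds),\qquad k\ge0 .
\]
The sum $\sum_kZ_k$ has spectral density
\[
\int_0^1|\hat{\mathfrak K}(sp)|^2s^{n-1}\,ds\asymp(1+|p|)^{-n},
\]
and the same integral over $(0,\infty)$ equals $a_n^{-1}|p|^{-n}$. Hence, up to an additive constant, both fields above have the form
\begin{equation}\label{e:field}
h=F+\sum_{k\ge0}Z_k
\end{equation}
with $F$ smooth and independent of the $Z_k$. Additive constants will not affect geodesics, and we may condition on $F$. So from now on $h$ is given by \eqref{e:field} with $F$ deterministic, unless stated otherwise. We write $h_k\coloneqq F+Z_0+\dots+Z_{k-1}$.

\subsection{Weak LQG metrics}

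\begin{definition}\label{d:weak}
A \emph{weak LQG metric} with parameter $\xi>0$ is a measurable map $h\mapsto D_h$ from distributions to metrics on $\R^n$ with the following properties. In $(i)$--$(iii)$, $h$ is the LGF plus a possibly random continuous function.
\begin{enumerate}[$(i)$]
\item For each open set $U$, $D_h(\cdot,\cdot\,;U)$ is a.s.\ a function of $h|_U$.
\item Almost surely, $D_{h+f}=e^{\xi f}\cdot D_h$ for all continuous $f$.
\item For each $z$, a.s.\ $D_{h(\cdot+z)}=D_h(\cdot+z,\cdot+z)$.
\item There are constants $\cc(r)>0$ with the following property. If $h$ is the LGF and $\langle h\rangle_r$ is its average over $\partial B(0,r)$, then the laws of
\[
\cc(r)^{-1}e^{-\xi\langle h\rangle_r}D_h(r\cdot,r\cdot),\qquad r>0,
\]
are tight for locally uniform convergence, and every limit law is carried by functions which are positive off the diagonal.
\end{enumerate}
\end{definition}

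\begin{theorem}[{\cite[Thm.~1.2]{DGZ}, \cite{CZ}; for $n=2$ \cite{DDDF,DFGPS}}]
Let $n\ge2$, and let $\xi$ be subcritical, that is, $Q(\xi)>\sqrt{2n}$ for the distance exponent $Q$ of \cite{DGZ}. For suitable mollifications $h_\eps$ of the field, the renormalized metrics $\inf_P\int_Pe^{\xi h_\eps}|dz|$ are tight, and every subsequential limit is given by a weak LQG metric.
\end{theorem}

We fix a weak LQG metric and use only Definition~\ref{d:weak}. On a torus, $(i)$ and $(iii)$ define consistent internal metrics on small balls, and $D_h$ is the length metric which they generate. We normalize $\cc(1)=1$ and put
\[
D\coloneqq D_h,\qquad D^k\coloneqq e^{-\xi h_k}\cdot D,\qquad
\cc_k\coloneqq\cc(2^{-k}),\qquad\lambda_k(z)\coloneqq\cc_k\,e^{\xi h_k(z)} .
\]

\begin{lemma}\label{l:basic}
\begin{enumerate}[$(i)$]
\item The internal metric of $D^k$ on $U$ is determined by the white noise at scales $s\le2^{-k}$ in the $2^{-k-3}$-neighborhood of $U$.
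\item For every $q>0$ there are moduli such that, for all $z$ and $k$, the ball $B(z,2^{-k})$ is round at level $\cc_k$ for $D^k$ with probability at least $1-q$.
\item $\sup_k|\log\cc_{k+1}-\log\cc_k|<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ holds since $D^k=D_{h-h_k}$.

For $(ii)$ we may take $h$ to be the LGF and $z=0$. Equicontinuity and positivity in Definition~\ref{d:weak}$(iv)$ give \eqref{e:round} for $D$ at level $\cc_ke^{\xi\langle h\rangle_{2^{-k}}}$ with probability close to one. The upper bound holds for internal distances by the chaining argument above. Moreover, the law of the supremum of $|h_k-\langle h\rangle_{2^{-k}}|$ over $B(0,2^{2-k})$ does not depend on $k$. Weyl scaling now gives the claim.

For $(iii)$, apply Definition~\ref{d:weak}$(iv)$ at the scales $r$ and $2r$ to the distance $D(0,re_1)$.
\end{proof}

\subsection{Counting Cameron--Martin shifts}

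For $\psi\in\mathcal C_c^\infty(M)$, let $\|\psi\|$ be the Cameron--Martin norm of $\xi^{-1}(\log2)\,\psi$. It is bounded by a constant times the $H^{n/2}$-norm of $\psi$.

\begin{lemma}\label{l:norm}
Let $\mathcal C$ consist of at most $N$ grid balls of each of the radii $\varrho_i=\varrho L^{-i}$, $0\le i\le m$. Then $\|\psi_{\mathcal C}\|^2\le C_N(m+1)$.
\end{lemma}

\begin{proof}
Adding the balls in order of decreasing radius, write $\psi_{\mathcal C}=\sum_if_i$. Each $f_i$ is supported in $N$ balls of radius $\varrho_i$, and $|\nabla^lf_i|\le C\varrho_i^{-l}$ for $l\le2n$. Thus $|\hat f_i(p)|\le C\varrho_i^n(1+\varrho_i|p|)^{-2n}$, and
\[
|\hat\psi_{\mathcal C}(p)|\le C\min(\varrho,|p|^{-1})^n\,(1+\varrho_m|p|)^{-n}.
\]
Now integrate, or sum, the square of this bound against $(1+|p|)^n$.
\end{proof}

\begin{lemma}\label{l:count}
Let $(\psi_\alpha)_{\alpha\in\mathcal I}$ be a finite family with $\|\psi_\alpha\|\le\sigma$, and let $\mathcal A_\alpha$ be sets of metrics. Assume that for every metric $d'$ there are at most $m$ indices $\alpha$ with $2^{\psi_\alpha}\cdot d'\in\mathcal A_\alpha$. Then for all $u>0$,
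\[
\sum_{\alpha}\PP[D\in\mathcal A_\alpha]\le m\,e^{\sigma u+\sigma^2/2}+|\mathcal I|\,e^{-u^2/2}.
\]
\end{lemma}

\begin{proof}
Let $f=-\xi^{-1}(\log2)\psi_\alpha$, and let $\Xi$ be the Gaussian variable of variance $v=\|\psi_\alpha\|^2$ associated with the shift $f$. We have $D_{h-f}=2^{\psi_\alpha}\cdot D$. By the Cameron--Martin theorem,
\begin{align*}
\PP[D\in\mathcal A_\alpha,\ \Xi\le\sigma u]
&=\EE\big[e^{\Xi-v/2};\ D_{h-f}\in\mathcal A_\alpha,\ \Xi-v\le\sigma u\big]\\
&\le e^{\sigma u+\sigma^2/2}\,\PP[2^{\psi_\alpha}\cdot D\in\mathcal A_\alpha].
\end{align*}
Also $\PP[\Xi>\sigma u]\le e^{-u^2/2}$. Sum over $\alpha$.
\end{proof}

\section{Regular points on geodesics}

In Sections 2--4 we fix disjoint closed sets $X,Y\subset M$, a compact set $K$ disjoint from both, and $T_0<\infty$. We choose $l_0\ge0$ such that the closed $10\cdot2^{-l_0}$-neighborhood $K^+$ of $K$ is disjoint from $X\cup Y$, and such that $|\nabla F|\le2^{l_0}$ on $K^+$. For a metric $d$ we write
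\[
T\coloneqq d(X,Y),\qquad\tau\coloneqq d(X,\cdot).
\]
Given a small $\zeta>0$, to be fixed in Section~\ref{s:merging}, and a large integer $j$, we put
\[
\eps\coloneqq2^{-j},\qquad
\delta_-\coloneqq\eps^{1-9\zeta},\qquad
\delta_*\coloneqq\eps^{1-10\zeta},\qquad
\delta_+\coloneqq\eps^{1-11\zeta}.
\]
Constants $C,c$ depend only on $M$, $\xi$, and the moduli and the bound in Lemma~\ref{l:basic}. In particular they do not depend on $\zeta$. The threshold in `for large $j$' may also depend on $\zeta$, $l_0$, $T_0$, the diameter of $K$ and $\sup_{K^+}|F|$.

\subsection{Tame scales}

The scale $k$ is \emph{$\Lambda$-tame at $z$} if the sphere $\partial B(z,2^{-k})$ has $D$-diameter at most $\Lambda\lambda_k(z)$, and its $D$-distance from $\partial B(z,2^{-k-1})$ is at least $\Lambda^{-1}\lambda_k(z)$.

\begin{lemma}\label{l:tame}
For every $A\ge1$ there is $\Lambda>1$ with the following property. Let $z$ be within $2^{-l_0}$ of $K$, and let $l\ge l_0$ and $w\ge10$ be integers. With probability at least $1-e^{-Aw}$, at least $w/20$ of the scales in $(l,l+w]$ are $\Lambda$-tame at $z$.
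\end{lemma}

\begin{proof}
Consider $\lfloor w/5\rfloor$ scales $k\in(l,l+w]$ in a progression of step $5$. Let $E_k$ be the event that the two bounds hold for the internal metric of $D^k$ on the annulus $\{2^{-k-2}<|\cdot-z|<2^{-k+1}\}$, with $\Lambda_0$ and $\cc_k$ in place of $\Lambda$ and $\lambda_k(z)$. By Lemma~\ref{l:basic} and \eqref{e:sphere}, these events are independent, and their probability tends to one uniformly as $\Lambda_0\to\infty$. For large $\Lambda_0$, at least three quarters of them occur with probability at least $1-\frac12e^{-Aw}$.

Next put
\[
G_k\coloneqq2^{-k}\sup_{B(z,2^{1-k})}|\nabla h_k|,\qquad
S_i\coloneqq2^{-i}\sup_{B(z,2^{1-i})}|\nabla Z_i| .
\]
The $S_i$ are independent, and $\EE e^{S_i}\le C$. Since $G_k\le1+\sum_{i<k}2^{i-k}S_i$, we have
\[
\sum_{l<k\le l+w}G_k\le w+\sum_ic_iS_i\qquad\text{with }0\le c_i\le1,\quad\sum_ic_i\le w .
\]
By the exponential Chebyshev inequality, this sum is at most $C(A)w$ with probability at least $1-\frac12e^{-Aw}$. Then $G_k\le40\,C(A)$ for at least three quarters of the chosen scales. A scale for which both properties hold is tame, since $D=e^{\xi h_k}\cdot D^k$.
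\end{proof}

\subsection{Bounded distortion at all scales}

A point $z$ is \emph{regular below radius $\varrho$ at level $\lambda$} for $d$ if there are numbers $\lambda^{(i)}>0$, $i\ge0$, with $\lambda^{(0)}=\lambda$ such that, writing $\varrho_i=\varrho L^{-i}$,
\begin{equation}\label{e:regular}
d\big(u,\partial B(u,s\varrho_i)\big)\ge\omega_-(s)\lambda^{(i)},\qquad d(u,v)\le\omega_+(s)\lambda^{(i)}
\end{equation}
for all $i\ge0$, $u\in\bar B(z,\varrho_i)$, $s\in(0,1]$ and $v\in\bar B(u,s\varrho_i)$. The moduli are fixed once and for all by the next lemma.

\begin{lemma}\label{l:tree}
There are moduli with the following property. Let $l\ge0$, $g\ge1$ and $v_0\in N_{2^{-l}}$. Outside an event of probability at most $Ce^{-2^g}$, the following holds provided that
\[
2^{-l}\sup_{B(v_0,2^{2-l})}|\nabla h_l|\le2^g .
\]
Every path from $\bar B(v_0,2^{-l}/10)$ to the complement of $B(v_0,2^{-l})$ contains a point of $\bar B(v_0,2^{-l-1})$ which is regular for $D$ below radius $2^{-l-7g}$, at level $\lambda_{l+7g}(v)$ for some $v\in B(v_0,2^{-l})$.
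\end{lemma}

\begin{proof}
Put $k_i=l+7i$ and $\varrho_i=2^{-k_i}$.

\paragraph{Embedded trees}
An \emph{embedded tree} is a binary tree with root $v_0$ whose vertices of generation $i$ are points of $N_{\varrho_i}$, subject to the following rule. A vertex $v$ of generation $i$ is either a leaf or has two children, which lie within $\varrho_{i+1}/10$ of the spheres $\partial B(v,\varrho_i/5)$ and $\partial B(v,2\varrho_i/5)$ respectively. We note three facts.
\begin{itemize}
\item There are at most $C^s$ finite embedded trees with $s$ leaves.
\item All descendants of $v$ lie in $B(v,\varrho_i/2)$.
\item Siblings of generation $i+1$ are at distance at least $\varrho_i/6>11\varrho_{i+1}$. So the balls $B(v,5\varrho_{i(v)})$ of two vertices are disjoint unless one vertex descends from the other. Here $i(v)$ denotes the generation.
\end{itemize}
A path as in the statement which passes within $\varrho_i/10$ of $v$ crosses both spheres around $v$. It therefore carries an embedded tree without leaves, all of whose vertices $v$ are within $\varrho_{i(v)}/10$ of the path. Every ray of this tree converges to a point of the path.

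For a vertex $v$ of generation $i$, set
\[
S_v\coloneqq\varrho_i\sup_{B(v,4\varrho_i)}|\nabla(h_{k_{i+1}}-h_{k_i})|,\qquad
G_v\coloneqq\varrho_i\sup_{B(v,4\varrho_i)}|\nabla h_{k_i}| .
\]
For a child $v'$ of $v$ we have
\begin{equation}\label{e:child}
G_{v'}\le(G_v+S_v)/L .
\end{equation}
Call $v$ \emph{good} if $S_v\le A$ and $B(v,\varrho_i)$ is round at level $\cc_{k_i}$ for $D^{k_i}$, and \emph{bad} otherwise. Given $q>0$, we can choose $A$ and the moduli so that each vertex is bad with probability at most $q$. By Lemma~\ref{l:basic}$(i)$, the leaves of a fixed embedded tree are good or bad independently.

\paragraph{Two union bounds}
For a fixed embedded tree the variables $S_v$ are all independent, because different generations use different $Z_k$. Moreover $\EE e^{S_v}\le C$. If $A$ is large, then outside an event of probability at most $e^{-2^g}$,
\begin{equation}\label{e:sumS}
\sum_{i(v)<g}S_v\le A\,2^g\qquad\text{for every embedded tree}.
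\end{equation}
Next, the probability that some finite embedded tree with $s\ge2^g$ leaves has at least $s/2$ bad leaves is at most $\sum_{s\ge2^g}(2C\sqrt q)^s$. For small $q$ this is at most $2e^{-2^g}$. We exclude both events.

\paragraph{A good ray}
Consider the tree carried by a path. By \eqref{e:child}, \eqref{e:sumS} and $G_{v_0}\le2^g$, the sum of $G_v$ over generation $g$ is at most $2A\,2^g$. Hence $G_v\le4A$ for at least half of the vertices of generation $g$.

Suppose that none of these starts an infinite ray of good vertices. Below each of them, cut the tree at the first bad vertices, and make the other vertices of generation $g$ leaves. By K\"onig's lemma we obtain a finite embedded tree with $s\ge2^g$ leaves, of which at most $2^{g-1}$ are not bad. This was excluded.

So there is a ray of good vertices $v_g,v_{g+1},\dots$ with $G_{v_g}\le4A$. By \eqref{e:child}, $G_{v_i}\le4A$ for all $i\ge g$. Thus $B(v_i,\varrho_i)$ is round for $D$ at level $\lambda_{k_i}(v_i)$, with the moduli multiplied by $e^{\pm16\xi A}$. The limit of the ray is within $\varrho_i/2$ of $v_i$ for every $i$, and is the required point.
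\end{proof}

\subsection{Regular points at a prescribed level}

\begin{proposition}\label{p:regular}
There is a constant $C_0$ such that, for small $\zeta$ and large $j$, the following holds with probability at least $1-C\eps$. Suppose that $T\le T_0$, that $P$ is a $D$-geodesic from $X$ to $Y$, and that $P(t)\in K$. Then there is $t^*$ with $|t^*-t|\le\delta_*$ such that $P(t^*)$ lies within $2^{-l_0}$ of $K$ and is regular below a dyadic radius $\varrho\in[\eps^{C_0},2^{-l_0}]$, at a level in $[\eps^{\zeta/2}\delta_*,\ \eps^{-\zeta/2}\delta_*]$.
\end{proposition}

\begin{proof}
Let $\Lambda$ be given by Lemma~\ref{l:tame} for $A=3(n+1)$. Choose an even integer $C_0$ with $(1-\Lambda^{-2})^{C_0/60}\le\frac14$. Put
\[
J\coloneqq C_0j,\qquad w\coloneqq\lceil\zeta^3j\rceil,
\]
and let $\Lambda'$ be given by Lemma~\ref{l:tame} for $A=(n+1)C_0\zeta^{-3}$.

\paragraph{The good event}
By union bounds, the following hold with probability at least $1-C\eps$.
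\begin{enumerate}[$(a)$]
\item At every $z\in N_{2^{-J}}$ within $2^{-J}$ of $K$, at least $J/60$ of the scales in $(l_0,J/2]$ are $\Lambda$-tame. Moreover, any $w$ consecutive scales in $(l_0,J]$ include a $\Lambda'$-tame one.
\item On $K^+$ we have $2^{-k}|\nabla h_k|\le C\sqrt j$ and $|h_{k'}-h_k|\le C\sqrt{j(k'-k)}$ for $0\le k\le k'\le J$.
\item The conclusion of Lemma~\ref{l:tree} holds for all $l\le J$ and all $v_0\in N_{2^{-l}}\cap K^+$, where $j^2\le2^g<2j^2$.
\end{enumerate}
Here $(b)$ follows from Gaussian tail bounds for $\nabla Z_i$ on balls of radius $2^{-i}$, and for $h_{k'}-h_k$ on the net $N_{2^{-J}}$. Together with Lemma~\ref{l:basic}$(iii)$ it gives
\begin{equation}\label{e:slow}
|\log\lambda_{k'}(z')-\log\lambda_k(z)|\le C\sqrt{j(k'-k+1)}
\end{equation}
for $k\le k'\le J$, whenever $|z-z'|\le2^{1-k}$ and the segment $[z,z']$ lies in $K^+$.

\paragraph{Time spent near a point}
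Choose $z\in N_{2^{-J}}$ within $2^{-J}/10$ of $P(t)$. For $l_0\le l\le J$, let $t_l$ be the time between the first and the last visit of $P$ to $\bar B(z,2^{-l})$. Both visits take place on the boundary sphere, and $P$ is a geodesic. So if $l<J$ is $\Lambda$-tame, then
\begin{equation}\label{e:time}
t_{l+1}+\Lambda^{-1}\lambda_l(z)\le t_l\le\Lambda\lambda_l(z),
\end{equation}
and the same holds for $\Lambda'$. In particular, $t_{l+1}\le(1-\Lambda^{-2})t_l$ at $\Lambda$-tame scales. By $(a)$,
\[
t_{J/2+1}\le4^{-j}T_0\le\delta_* .
\]
The sequence $t_l$ is non-increasing. Comparing with nearby $\Lambda'$-tame scales, and using \eqref{e:slow} and \eqref{e:time}, we find for large $j$ that
\begin{equation}\label{e:time2}
|\log t_l-\log\lambda_l(z)|\le C\zeta^{3/2}j,\qquad l_0+w\le l\le J/2+1 .
\end{equation}
By \eqref{e:slow} with $k=0$, this gives $t_{l_0+w}\ge e^{-C\zeta^{3/2}j}>\delta_*$ for small $\zeta$.

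\paragraph{Choice of the point}
Let $l$ be the first scale with $t_l\le\delta_*$. Then \eqref{e:time2} applies to $l-1$ and $l$, so that $|\log\lambda_l(z)-\log\delta_*|\le C\zeta^{3/2}j$. Apply $(c)$ at radius $2^{-l-1}$, with a root within $2^{-l-1}/10$ of $P(t)$. The gradient hypothesis holds by $(b)$. We obtain a point $P(t^*)\in\bar B(z,2^{-l})$, which is regular below radius $2^{-l-1-7g}\ge2^{-J}$. We have $|t^*-t|\le t_l\le\delta_*$. By \eqref{e:slow}, the level of $P(t^*)$ differs from $\lambda_l(z)$ by a factor of at most $e^{C\sqrt{j\log j}}$. Since $C\zeta^{3/2}\le\frac\zeta4\log2$ for small $\zeta$, the claim follows.
\end{proof}

\section{Surgery along geodesics}

Let $\GG$ be the set of grid balls $b$ with $2b\subset K^+$ and radius in $[\eps^{2C_0},2^{-l_0}]$. For large $j$ we have $|\GG|\le\eps^{-C}$. A grid ball $b$ of radius $\varrho$ is \emph{$\delta$-solid} for $d$ if
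\[
d\big(u,\partial B(u,\varrho/4)\big)\ge\delta\qquad\text{for all }u\in\bar b .
\]
If $0\le\psi\le1$, such a ball is $\delta/2$-solid for $2^{-\psi}\cdot d$.

\begin{lemma}\label{l:solid}
During a time interval of length $\ell\ge\delta$, a path from $X$ to $Y$ meets at most $Cj\ell/\delta$ balls of $\GG$ which are $\delta$-solid.
\end{lemma}

\begin{proof}
After meeting such a ball $b$, the path stays in $2b$ for a time $\delta$. Each point belongs to at most $Cj$ of the balls $2b$ with $b\in\GG$.
\end{proof}

\subsection{Ties}

A ball $b\in\GG$ is \emph{tied} for $d$ if $T\le T_0$, the ball is $\delta_-$-solid, some geodesic from $X$ to $Y$ meets $\frac14b$, and some path from $X$ to $Y$ of length at most $T+\eps$ avoids $b$.

\begin{lemma}\label{l:ties}
For large $j$, the expected number of balls which are tied for $D$ is at most $\eps^{-1+17\zeta}$.
\end{lemma}

\begin{proof}
Put $s=3\eps/\delta_-$. Suppose that $b$ is tied for $d$, and let $d'=2^{-u\psi_b}\cdot d$ with $u\in[s,1]$. The geodesic spends a time at least $\delta_-$ in $\frac12b$, so
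\[
d'(X,Y)\le T-(1-2^{-s})\delta_-\le T-\tfrac32\eps .
\]
Paths which avoid $b$ keep their length, which is at least $T$. Hence every path from $X$ to $Y$ of $d'$-length at most $d'(X,Y)+\eps$ meets $b$. In particular, $b$ is not tied for $d'$.

We apply Lemma~\ref{l:count} to the functions $is\psi_b$, with $b\in\GG$ and $1\le i\le1/s$, and to the sets of metrics for which $b$ is tied. Fix $d'$. By the above, for each $b$ there is at most one $i$ such that $b$ is tied for $2^{is\psi_b}\cdot d'$. All balls for which such an $i$ exists are $\delta_-/2$-solid for $d'$, and they are all met by a single path of $d'$-length at most $T_0+1$. By Lemma~\ref{l:solid} there are at most $Cj(T_0+1)/\delta_-$ of them. With $\sigma=C$ and $u=C\sqrt j$, Lemma~\ref{l:count} yields
\[
\lfloor1/s\rfloor\sum_{b\in\GG}\PP[b\text{ is tied}]\le Cj(T_0+1)\,\delta_-^{-1}e^{C\sqrt j}+1 .
\]
Since $s/\delta_-=3\eps^{-1+18\zeta}$, the claim follows.
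\end{proof}

\subsection{Double cones}

Put $\kappa\coloneqq1/100$ and $\eta\coloneqq\eps/80$. We take $j$ so large that $\eps\le\kappa\delta_-$.

\begin{definition}
Let $P$ be a $d$-geodesic from $X$ to $Y$. Let $\delta\in[\delta_-,\delta_+]$ and $t^*\in[\delta,T-\delta]$, and set
\[
S^\pm\coloneqq\bigcup_{0\le t\le\delta}\Ball_d\big(P(t^*\pm t),\ \kappa\max(t,\eta)\big).
\]
A continuous function $\psi\colon M\to[0,1]$ is a \emph{cone around $P$}, with \emph{apex time} $t^*$ and \emph{height} $\delta$, if $\psi=1$ on $P([t^*-\delta,t^*+\delta])$ and $\supp\psi\subset S^-\cup S^+$.
\end{definition}

The sets $S^\pm$ are closed, and $|\tau-t^*|\le(1+\kappa)\delta$ on both. We shall also use that a path $Q$ from $X$ to $Y$ of length at most $T+\eps$ satisfies
\begin{equation}\label{e:clock}
t-\eps\le\tau(Q(t))\le t\qquad\text{for all }t.
\end{equation}

\begin{lemma}\label{l:cone}
Let $\psi$ be a cone around $P$. Put $d'=2^{-\psi}\cdot d$, $T'=d'(X,Y)$ and $\tau'=d'(X,\cdot)$.
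\begin{enumerate}[$(i)$]
\item We have $\tau-2\delta\le\tau'\le\tau$ and $T-(1+\kappa)\delta\le T'\le T-\delta$.
\item Every path from $X$ to $Y$ of $d'$-length at most $T'+\delta/4$ meets $S^-$, $S^+$ and $\supp\psi$.
\item Every $d'$-geodesic which meets both $S^-$ and $S^+$ meets $\Ball_d(P(t^*),2\eta)$.
\item Let $Q$ be a path from $X$ to $Y$ of $d$-length at most $T+\eps$ which comes within $d$-distance $\kappa\delta$ of both points $P(t^*\pm\delta)$. Then one piece of $Q$ can be replaced by a path in $\{|\tau-t^*|\le2\delta\}$ so that the result has $d'$-length at most $T'+\delta/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\tau$ is $1$-Lipschitz for $d$, and $2^{-\psi}\ge\frac12$. Hence, if $\psi$ vanishes at all points of a path from $X$ to $z$ at which $\tau$ lies outside an interval $H$, then
\begin{equation}\label{e:gain}
\text{the $d'$-length of the path is at least }\tau(z)-|H|/2 .
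\end{equation}

$(i)$ The lower bounds follow from \eqref{e:gain} with $|H|=2(1+\kappa)\delta$. The path $P$ has $d'$-length at most $T-\delta$.

$(ii)$ For a path which misses $S^+$ or $S^-$, \eqref{e:gain} applies with $|H|=(1+2\kappa)\delta$. Its $d'$-length is then at least $T-(\frac12+\kappa)\delta>T'+\delta/4$. A path which misses $\supp\psi$ has $d'$-length at least $T$.

$(iii)$ The geodesic has a possibly trivial subsegment with endpoints $u\in S^-$ and $v\in S^+$, and with no other point in $S^-\cup S^+$. Choose $s,t\in[0,\delta]$ such that $u$ and $v$ lie in the defining balls around $P(t^*-s)$ and $P(t^*+t)$. If $s\le\eta$ or $t\le\eta$, we are done. Otherwise, the subsegment has $d'$-length at least $d(u,v)\ge(1-\kappa)(s+t)$. But the route along $P$ shows that $d'(u,v)\le(\kappa+\frac12)(s+t)$. This is a contradiction.

$(iv)$ Let $d(Q(s_\pm),P(t^*\pm\delta))\le\kappa\delta$. By \eqref{e:clock}, $s_+-s_-\ge2\delta-2\kappa\delta-\eps$. Replace $Q([s_-,s_+])$ by $P([t^*-\delta,t^*+\delta])$ and two links, each of $d$-length at most $2\kappa\delta$. The new path has $d'$-length at most
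\[
T-\delta+6\kappa\delta+2\eps\le T'+9\kappa\delta .\qedhere
\]
\end{proof}

At a regular point a cone can be chosen from a small deterministic family.

\begin{lemma}\label{l:family}
For large $j$ there is a deterministic family $\mathcal F$ of pairs $(b,\psi)$, with $b\in\GG$, $\psi$ smooth, $0\le\psi\le1$ and $\supp\psi\subset b$, which has the following properties.
\begin{enumerate}[$(i)$]
\item Each $b$ occurs in at most $\eps^{-C\zeta}$ pairs, and $\|\psi\|^2\le C\zeta j$ for every pair.
\item Let $P$ be a $d$-geodesic from $X$ to $Y$, and let $P(t^*)$ be a regular point as in Proposition~\ref{p:regular}. Then there is $(b,\psi)\in\mathcal F$ such that $b$ is $\delta_-$-solid and $\psi$ is a cone around $P$ with apex time $t^*$ and some height $\delta$. Moreover, there are $\delta_-$-solid balls $b_\pm\in\GG$ with
\[
P(t^*\pm\delta)\in\tfrac14b_\pm,\qquad b_\pm\subset\Ball_d\big(P(t^*\pm\delta),\kappa\delta\big).
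\]
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a dyadic $\theta\le\frac14$ with $\omega_+(2\theta)\le\kappa\,\omega_-(1/L)$. Let $z=P(t^*)$ be regular below radius $\varrho$. In the notation of \eqref{e:regular}, put $\delta_i\coloneqq d(z,\partial B(z,\varrho_i))$. Then
\[
\delta_i\le\omega_+(1)\lambda^{(i)},\qquad
\delta_{i+1}\ge\omega_-(1/L)\lambda^{(i)},\qquad
\delta_i-\delta_{i+1}\ge\omega_-(1/2)\lambda^{(i)} .
\]
Take $\delta\coloneqq\delta_1$. For large $j$ we have $\delta\in[\delta_-,\delta_+]$. Also $t^*\in[\delta,T-\delta]$, since $X$ and $Y$ lie outside $B(z,\varrho)$. The first and third inequalities give $\delta_{i+1}\le(1-c)\delta_i$. So $\delta_m\le\eta$ for a deterministic $m\le C\zeta j$.

For $|t|\le\delta$ we have $P(t^*+t)\in\bar B(z,\varrho_1)$. Let $i\in[1,m]$ be maximal with $P(t^*+t)\in\bar B(z,\varrho_i)$. Choose a grid ball $b(t)$ of radius $\theta\varrho_i$ with $P(t^*+t)\in\frac14b(t)$. All its points are within $d$-distance
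\[
\omega_+(2\theta)\lambda^{(i)}\le\kappa\,\delta_{i+1}\le\kappa\max(|t|,\eta)
\]
of $P(t^*+t)$. Here we used that $|t|\ge\delta_{i+1}$ if $i<m$. Thus $\psi\coloneqq\psi_{\mathcal C}$, with $\mathcal C=\{b(t):|t|\le\delta\}$, is a cone around $P$.

Let $b$ be a grid ball of radius $\varrho/4$ with $z\in\frac14b$. It contains $B(z,2\varrho_1)$, and hence $\supp\psi$. Let $b_\pm$ be grid balls of radius $\theta\varrho_1$ with $P(t^*\pm\delta)\in\frac14b_\pm$. Their points are within $d$-distance $\kappa\delta_2\le\kappa\delta$ of $P(t^*\pm\delta)$. All three balls lie in $B(z,\varrho)$, so they are $c\lambda^{(0)}$-solid by \eqref{e:regular}. For large $j$ they belong to $\GG$, and $c\lambda^{(0)}\ge\delta_-$.

It remains to define $\mathcal F$. Given $b\in\GG$ of radius $\varrho/4$, choose a point $v\in N_{\varrho_m}\cap b$. For each $1\le i\le m$, choose any set of grid balls of radius $\theta\varrho_i$ with centers in $B(v,3\varrho_i)$. Let $\mathcal C$ be the union of these sets, and include $(b,\psi_{\mathcal C})$ in $\mathcal F$ if $\supp\psi_{\mathcal C}\subset b$. The pair constructed above is of this form, with $v$ a point of the net closest to $z$. There are at most $C^m$ choices for each $b$, and $\|\psi_{\mathcal C}\|^2\le Cm$ by Lemma~\ref{l:norm}.
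\end{proof}

\subsection{Locating the surgery}

Fix an interval $I$ of length $\eps^\zeta$, and let $I^+$ be the concentric interval of length $3\eps^\zeta$. We take $j$ so large that $\eps^\zeta\ge100\,\delta_+$. A \emph{separated pair over $I$} for $d$ consists of a geodesic $P$ from $X$ to $Y$ with $I^+\subset[0,T]$, and a path $Q$ from $X$ to $Y$ of length at most $T+\eps$, such that
\[
Q|_{I^+}\text{ is a geodesic},\qquad d\big(P(I^+),Q(I^+)\big)>8\eta .
\]
For $(b,\psi)\in\mathcal F$, let $\mathcal A_{b,\psi}$ be the set of metrics for which $b$ is $\delta_-$-solid and there is a separated pair $(P,Q)$ over $I$ with the following two properties:
\begin{itemize}
\item $\psi$ is a cone around $P$, with an apex time $t^*\in I$ and some height $\delta$;
\item $Q$ comes within distance $\kappa\delta$ of both points $P(t^*\pm\delta)$.
\end{itemize}

\begin{lemma}\label{l:locate}
For large $j$ and every metric $d'$, there are at most $\eps^{-C\zeta}$ pairs $(b,\psi)\in\mathcal F$ with $2^\psi\cdot d'\in\mathcal A_{b,\psi}$.
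\end{lemma}

\begin{proof}
For each such pair, fix $P$, $Q$, $t^*$ and $\delta$ as in the definition of $\mathcal A_{b,\psi}$.

\begin{claim}\label{cl:apex}
The apex times of any two such pairs differ by at most $20\delta_+$.
\end{claim}

\begin{proof}
Suppose not. Label the objects belonging to the two pairs by $1$ and $2$, in such a way that the heights satisfy $\delta^1\le\delta^2$. Write $d_i=2^{\psi_i}\cdot d'$ and $\tau_i=d_i(X,\cdot)$. Lemma~\ref{l:cone} applies to each of $d_1$ and $d_2$, with the same $d'$. By part $(i)$ we have $|\tau_1-\tau_2|\le2\delta_+$, and therefore
\begin{equation}\label{e:where}
|\tau_1-t_1^*|\le2\delta_+\ \text{ on }S_1^\pm,\qquad
|\tau_1-t_2^*|\le4\delta_+\ \text{ on }S_2^\pm .
\end{equation}

Let $R$ be either $P_1$ or $Q_1$. By Lemma~\ref{l:cone}$(iv)$ for the first cone, a modification of $R$ has $d'$-length at most $T'+\delta^1/4\le T'+\delta^2/4$. By Lemma~\ref{l:cone}$(ii)$ for the second cone, this modification meets both $S_2^-$ and $S_2^+$. The newly inserted piece lies in $\{|\tau_1-t_1^*|\le2\delta_+\}$, which is disjoint from $S_2^\pm$ by \eqref{e:where}. So $R$ itself meets both sets.

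By \eqref{e:clock} and \eqref{e:where}, it does so at times within $5\delta_+$ of $t_2^*\in I$. These times belong to $I^+$. Hence the piece of $R$ between the two visits is a $d_1$-geodesic of length at most $10\delta_+$. Its starting point has $d_1$-distance more than $14\delta_+$ from $\supp\psi_1$, again by \eqref{e:where}. The metrics $d_1$ and $d'$ give the same length to paths outside $\supp\psi_1$, so this piece is also a $d'$-geodesic. By Lemma~\ref{l:cone}$(iii)$ for the second cone, it meets $\Ball_{d_2}(P_2(t_2^*),2\eta)$.

Thus both $P_1(I^+)$ and $Q_1(I^+)$ meet this ball. Since $d_1\le2d'\le2d_2$, we obtain $d_1(P_1(I^+),Q_1(I^+))\le8\eta$. This contradicts the fact that $(P_1,Q_1)$ is separated.
\end{proof}

Now fix a path from $X$ to $Y$ of $d'$-length at most $T'+\eps$, parametrized by $d'$-length. By Lemma~\ref{l:cone}$(ii)$ it meets $\supp\psi\subset b$ for each of our pairs. By Lemma~\ref{l:cone}$(i)$ and \eqref{e:clock}, it does so at a time within $5\delta_+$ of the corresponding apex time. By Claim~\ref{cl:apex}, all these times lie in an interval of length $30\delta_+$. The balls $b$ are $\delta_-/2$-solid for $d'$, so by Lemma~\ref{l:solid} there are at most $Cj\delta_+/\delta_-=Cj\eps^{-2\zeta}$ of them. Lemma~\ref{l:family}$(i)$ concludes the proof.
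\end{proof}

\section{Merging of geodesics}\label{s:merging}

\subsection{Halving the distance}

\begin{proposition}\label{p:close}
There is $\zeta>0$ such that, for large $j$, the following holds for $D$ with probability at least $1-\eps^{2\zeta}$. Suppose that $T\le T_0$, that $P$ is a geodesic from $X$ to $Y$, and that $Q$ is a path from $X$ to $Y$ of length at most $T+\eps$. Let $H\subset[0,T]$ be an interval of length $4\eps^\zeta$ such that $P(H)\subset K$ and $Q|_H$ is a geodesic. Then
\[
D\big(P(H),Q(H)\big)\le\eps/10 .
\]
\end{proposition}

\begin{proof}
Put $N\coloneqq\lfloor\eps^\zeta/(20\delta_+)\rfloor$, so that $N\ge c\,\eps^{-1+12\zeta}$. Let $\mathcal E$ be the event that the conclusion of Proposition~\ref{p:regular} holds and fewer than $N/2$ balls are tied. By Lemma~\ref{l:ties} and Markov's inequality, $\PP[\mathcal E^c]\le C\eps^{5\zeta}$.

If the assertion fails, then one of the intervals $I=[i\eps^\zeta,(i+1)\eps^\zeta]\subset[0,T_0]$, with $i$ an integer, satisfies $I^+\subset H$. So the following event $\mathcal S_I$ occurs: $T\le T_0$, and there is a separated pair $(P,Q)$ over $I$ with $P(I^+)\subset K$.

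Fix $I$, and suppose that $\mathcal E\cap\mathcal S_I$ occurs. Choose $N$ times in $I$ which are at distance at least $10\delta_+$ from each other and from the ends of $I$. For each of them, Proposition~\ref{p:regular} and Lemma~\ref{l:family} provide a pair $(b,\psi)\in\mathcal F$ and two balls $b_\pm$. On $\supp\psi$ and on $b_\pm$, the function $\tau$ differs from the chosen time by at most $3\delta_+$. Different times therefore give different pairs and different balls.

For at least $N/2$ of the times, neither $b_-$ nor $b_+$ is tied. Then $Q$ meets both balls, and so $D\in\mathcal A_{b,\psi}$. Hence
\[
\frac N2\,\PP[\mathcal E\cap\mathcal S_I]\le\sum_{(b,\psi)\in\mathcal F}\PP[D\in\mathcal A_{b,\psi}] .
\]
We have $|\mathcal F|\le\eps^{-C}$. By Lemma~\ref{l:locate} and Lemma~\ref{l:count}, with $\sigma^2=C\zeta j$ and $u=C\sqrt j$, the right-hand side is at most $\eps^{-C\sqrt\zeta}$. Summing over $I$, the assertion fails with probability at most
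\[
C\eps^{5\zeta}+CT_0\,\eps^{1-13\zeta-C\sqrt\zeta}.
\]
The constants do not depend on $\zeta$, so we may fix $\zeta$ with $13\zeta+C\sqrt\zeta\le\frac12$.
\end{proof}

\subsection{Exact merging}

\begin{theorem}\label{t:merging}
Let $M$ be $\R^n$ or a flat torus, with $n\ge2$. There is $\chi>0$ such that the following holds for all disjoint closed sets $X,Y\subset M$.
\begin{enumerate}[$(i)$]
\item Almost surely there is at most one $D$-geodesic $P$ from $X$ to $Y$.
\item Let $K$ be compact and disjoint from $X\cup Y$, let $T_0<\infty$, and let $\eps_0$ be sufficiently small. With probability at least $1-\eps_0^\chi$, the following holds provided that $P$ exists and $T\le T_0$. Let $\eps\le\eps_0$ and $P([a,b])\subset K$. Let $Q$ be a path from $X$ to $Y$ of length at most $T+\eps$ such that $Q|_{[a,b]}$ is a geodesic. Then
\[
Q([a,b])\supset P([a+\eps^\chi,\,b-\eps^\chi]).
\]
\end{enumerate}
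The exponent $\chi$ depends only on $M$, $\xi$ and the data of Lemma~\ref{l:basic}. The threshold for $\eps_0$ depends in addition only on $l_0$, $T_0$, the diameter of $K$ and $\sup_{K^+}|F|$.
\end{theorem}

\begin{proof}
$(i)$ Exhaust $M\setminus(X\cup Y)$ by compact sets $K$, and let $T_0$ run through the integers. By the Borel--Cantelli lemma, almost surely for each of these choices the conclusion of Proposition~\ref{p:close} holds for all large $j$. Let $P$ and $P'$ be geodesics from $X$ to $Y$, and let $0<t<T$. Then $P(t)\notin X\cup Y$. Taking $Q=P'$ and $H\ni t$, we get $D(P(t),P'(t))\le8\eps^\zeta+\eps$ for all large $j$. So $P=P'$.

$(ii)$ Put $\chi=\zeta/2$. With probability at least $1-\eps_0^\chi$, the conclusion of Proposition~\ref{p:close} holds for all dyadic numbers up to $2\eps_0$. We may assume that $b-a\ge2\eps^\chi$, since otherwise there is nothing to prove. Let $\eps_1\in[\eps,2\eps)$ be dyadic. Put $\eps_i=2^{1-i}\eps_1$, $[a_1,b_1]=[a,b]$, and
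\[
[a_{i+1},b_{i+1}]\coloneqq[a_i+5\eps_i^\zeta,\ b_i-5\eps_i^\zeta].
\]
For small $\eps_0$ we have $a_i\le a+\eps^\chi/2$ and $b_i\ge b-\eps^\chi/2$ for all $i$.

We construct paths $Q_i$ from $X$ to $Y$, of length at most $T+\eps_i$, such that $Q_i|_{[a_i,b_i]}$ is a subsegment of $Q|_{[a,b]}$. Take $Q_1=Q$. Given $Q_i$, Proposition~\ref{p:close} provides times $s,t\in[a_i,a_i+4\eps_i^\zeta]$ and $s',t'\in[b_i-4\eps_i^\zeta,b_i]$ with
\begin{equation}\label{e:near}
D(P(s),Q_i(t))\le\eps_i/10,\qquad D(P(s'),Q_i(t'))\le\eps_i/10 .
\end{equation}
Since $Q_i$ is a geodesic between $t$ and $t'$, we have $|(t'-t)-(s'-s)|\le\eps_i/5$. Let $Q_{i+1}$ follow $P([0,s])$, then $Q_i([t,t'])$, then $P([s',T])$, with two links of length at most $\eps_i/9$. Its length is at most $T+\eps_i/2$. In its parametrization, the middle piece covers $[a_{i+1},b_{i+1}]$.

By \eqref{e:near} and compactness, $Q([a,b])$ contains points $P(s)$ and $P(s')$ with $s\le a+\eps^\chi$ and $s'\ge b-\eps^\chi$. The piece of $Q$ between them is a geodesic. Inserting it into $P$ gives a geodesic from $X$ to $Y$. By $(i)$, this piece equals $P([s,s'])$.
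\end{proof}

\begin{corollary}
Let $M$ be a flat torus and $x\ne y$. Almost surely there is a unique geodesic $P$ from $x$ to $y$. Moreover, for every $t>0$ there are neighborhoods of $x$ and $y$ such that every geodesic from one to the other contains $P([t,T-t])$.
\end{corollary}

\begin{proof}
The geodesic exists by compactness. Extend a geodesic between the two neighborhoods by short links to $x$ and $y$, and apply Theorem~\ref{t:merging} with $[a,b]=[t/2,T-t/2]$.
\end{proof}

\section{Confluence}\label{s:confluence}

\subsection{Pinched annuli}

Let $M=\R^n$. For $x\in\R^n$ and $r>0$, put $A(x,r)\coloneqq\{r/2<|\cdot-x|<3r\}$. A \emph{crossing} is a path in $\{r\le|\cdot-x|\le2r\}$ which joins the two boundary spheres and is a geodesic for the internal metric of $A(x,r)$. We call $A(x,r)$ \emph{pinched} if all crossings have a common point. This property depends only on the internal metric of $A(x,r)$, and it is invariant under multiplication of the metric by a constant. Every geodesic from $B(x,r)$ to the complement of $B(x,2r)$ contains a crossing.

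\begin{proposition}\label{p:pinched}
For the field \eqref{e:field}, the annulus $A(0,1)$ is pinched with probability at least $p_0>0$. The constant $p_0$ depends only on $n$, $\xi$, the data of Lemma~\ref{l:basic}, and a bound for $|F|+|\nabla F|$ on $B(0,10)$.
\end{proposition}

\begin{proof}
Let $X=\partial B(0,1)$, $Y=\partial B(0,2)$ and $A=A(0,1)$. By compactness there is a geodesic $P$ from $X$ to $Y$. Choose moduli such that $B(0,1)$ is round at level $1$ for $D$ with probability at least $\frac34$. On this event, $\omega_-(1)\le T\le\omega_+(1)$, and $P([3T/8,5T/8])$ lies in a deterministic compact set $K$ disjoint from $X\cup Y$.

By Theorem~\ref{t:merging}, there is a deterministic $\nu\in(0,\omega_-(1)/100)$ such that, with probability at least $\frac12$, the ball is round and the following holds.
\begin{equation}\label{e:mid}
\parbox{0.8\textwidth}{Every geodesic from $\Ball_D(P(T/4),4\nu)$ to $\Ball_D(P(3T/4),4\nu)$ passes through $P(T/2)$.}
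\end{equation}
Indeed, such a geodesic extends along $P$ to a path from $X$ to $Y$ of length at most $T+18\nu$, whose restriction to $[3T/8,5T/8]$ is part of the given geodesic. We work on this event.

\paragraph{A funnel}
Put $\Gamma_-=X\cup P([0,T/4])$ and $\Gamma_+=P([3T/4,T])\cup Y$. Fix a dyadic $\theta<1/100$ with $\omega_+(2\theta)\le\nu$. Let $\mathcal C_\pm$ consist of the grid balls $b$ of radius $\theta$ such that $\frac14b$ meets $\Gamma_\pm$. Let $U_\pm$ be the union of their closures. Every point of $U_\pm$ is within $D$-distance $\nu$ of $\Gamma_\pm$, so
\[
\tau\le T/4+\nu\ \text{ on }U_-,\qquad\tau\ge3T/4-\nu\ \text{ on }U_+ .
\]
Let $\psi=\psi_{\mathcal C_-\cup\mathcal C_+}$ and $D'=2^{-\beta\psi}\cdot D$. The function $\psi$ equals $1$ on the $\theta/4$-neighborhood of $\Gamma_-\cup\Gamma_+$. By \eqref{e:sphere}, there is a deterministic $\beta$ such that $D'(u,v;A)\le T/2+\nu$ for all $u\in X$ and $v\in Y$.

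\paragraph{The annulus is pinched for $D'$}
A crossing for $D'$ has a subsegment from a point $p\in U_-$ to a point $q\in U_+$ with no other point in $U_-\cup U_+$. Its $D$-length equals its $D'$-length, and is at most $T/2+\nu$. Hence $\tau(p)\ge T/4-2\nu$ and $\tau(q)\le3T/4+2\nu$. It follows that the points of $\Gamma_\mp$ closest to $p$ and $q$ lie on $P$, and that
\[
D(p,P(T/4))\le4\nu,\qquad D(q,P(3T/4))\le4\nu .
\]
A path from $p$ to $q$ which touches $X$ or $Y$ has $D$-length at least $T-3\nu>D(p,q)$. Therefore
\[
D(p,q)=D(p,q;A)\ge D'(p,q;A),
\]
and the subsegment is a $D$-geodesic. By \eqref{e:mid} it passes through $P(T/2)$.

\paragraph{Removing the shift}
The function $\psi$ takes at most a deterministic number $N$ of values. So for one deterministic value, $A$ is pinched for $2^{-\beta\psi}\cdot D$ with probability at least $1/(2N)$. By the Cameron--Martin theorem and the Cauchy--Schwarz inequality, $A$ is pinched for $D$ with probability at least $(2N)^{-2}e^{-\beta^2\|\psi\|^2}$.
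\end{proof}

If a function with a singularity at $x$ is added to the field, then the internal metrics of annuli around $x$ are still defined by Weyl scaling.

\begin{proposition}\label{p:many}
Let $h$ be the LGF on $\R^n$, let $x\in\R^n$ and $\alpha\in\R$, and let $f$ be smooth.
\begin{enumerate}[$(i)$]
\item For the field $h+f-\alpha\log|\cdot-x|$, almost surely $A(x,2^{-k})$ is pinched for infinitely many $k\ge0$, and the geodesic between any two spheres around $x$ with distinct dyadic radii is unique.
\item For the field $h$, almost surely $A(x,2^k)$ is pinched for infinitely many $k\ge0$.
\end{enumerate}
\end{proposition}

\begin{proof}
Assume $x=0$. A geodesic between concentric spheres stays in the closed annulus between them. Its uniqueness thus follows from Theorem~\ref{t:merging}$(i)$, after smoothing the singularity.

Let $r$ be dyadic. The map $h\mapsto\cc(r)^{-1}D_{h(\cdot/r)}(r\cdot,r\cdot)$ is a weak LQG metric with the same family of laws in Definition~\ref{d:weak}$(iv)$. So it satisfies Lemma~\ref{l:basic} with data independent of $r$. Up to a constant, the dilated field agrees on $A(0,1)$ with a field \eqref{e:field} whose smooth part $F_r$ is independent of the rest. The $\mathcal C^1$-norms of the $F_r$ on $B(0,10)$ are tight for $r\le1$ in case $(i)$, and for all $r$ in case $(ii)$. By Proposition~\ref{p:pinched}, the probability that $A(0,r)$ is pinched is bounded below. Hence both events in question have positive probability.

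The event in $(i)$ is measurable with respect to the restriction of $h$ to $B(0,\varrho)$, modulo constants, for every $\varrho>0$. These $\sigma$-fields are generated by a decreasing family of closed Gaussian subspaces. An element of the intersection of these subspaces is a distribution in $H^{-n/2}$ supported at the origin, and so it vanishes. The intersection of the $\sigma$-fields is therefore trivial, and the event has probability one.

Modulo constants, the law of $h$ is invariant under the inversion $z\mapsto z/|z|^2$. So the tail $\sigma$-field at infinity is trivial as well, which gives $(ii)$.
\end{proof}

\subsection{Typical points and infinite geodesics}

Recall the definition of a confluence point from the Introduction. A \emph{geodesic ray}, resp.\ a \emph{bi-infinite geodesic}, is an isometric embedding of $[0,\infty)$, resp.\ of $\R$.

\begin{theorem}\label{t:confluence}
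Let $n\ge2$, let $h$ be the LGF on $\R^n$, and let $D_h$ be any weak LQG metric.
\begin{enumerate}[$(i)$]
\item Every fixed point $x$ is almost surely a confluence point.
\item Almost surely there is no bi-infinite geodesic, and the ranges of any two geodesic rays coincide outside a compact set.
\end{enumerate}
\end{theorem}

\begin{proof}
Consider two disjoint pinched annuli around $x$ with dyadic radii. Let $p$ and $p'$ be common points of their respective crossings. The geodesic from the inner sphere of the smaller annulus to the outer sphere of the larger one is unique, and it contains $p$ and $p'$. So the geodesic from $p$ to $p'$ is unique as well.

$(i)$ By Proposition~\ref{p:many}, there are disjoint pinched annuli in $B(x,R)$ which shrink to $x$. Let $p_1,p_2,\dots$ be the corresponding points. A geodesic from a sufficiently small ball around $x$ to the complement of $B(x,R)$ passes through $p_1$ and $p_2$, and contains the unique geodesic between them. A geodesic from $x$ to the complement of $B(x,R)$ passes through every $p_i$. Since $p_i\to x$, this determines it between $x$ and $p_1$.

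$(ii)$ Take disjoint pinched annuli tending to infinity, with points $p_1,p_2,\dots$ Compact sets have finite diameter, so a ray leaves each of them for good. It therefore passes through $p_i$ for all large $i$, and between consecutive points it follows the unique geodesic. This proves the statement on rays. The two halves of a bi-infinite geodesic would be rays with no common point other than their origin.
\end{proof}

\subsection{Admissible manifolds}

Let $(M,g)$ be a closed manifold of even dimension $n$ which is admissible in the sense of \cite{DHKS}. This means that the critical GJMS operator $\mathsf P_g$ is positive on functions of mean zero. Let $h$ be the co-polyharmonic Gaussian field. Its covariance $k_g$ is the kernel of the inverse of $a_n\mathsf P_g$. For $|\gamma|<\sqrt{2n}$, the LQG measure $\mu_g^{\gamma h}$ satisfies
\begin{equation}\label{e:campbell}
\EE\int\Phi(h,x)\,d\mu_g^{\gamma h}(x)=\EE\int\Phi\big(h+\gamma k_g(x,\cdot),x\big)\,d\mathsf{vol}_g(x)
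\end{equation}
for all measurable $\Phi\ge0$; see \cite[Thm.~4.1]{DHKS}.

Suppose that $g=e^{2\varphi}|dx|^2$ in a coordinate chart, and let $V$ be a ball whose closure lies in the chart. There we have $\mathsf P_g=e^{-n\varphi}(-\Delta)^{n/2}$. By elliptic regularity, $k_g(x,y)-\log\frac1{|x-y|}$ is therefore smooth. On test functions of mean zero supported in $V$, the covariances of $h$ and of the LGF are both equivalent to the squared $H^{-n/2}$-norm, and they differ by a smoothing operator. By the Feldman--H\'ajek theorem \cite{Bog}, the laws of the two fields on $V$, modulo constants, are equivalent. So for every smooth function $f$, a weak LQG metric assigns to $h+f$ an internal metric on $V$.

\begin{theorem}\label{t:manifold}
Let $D$ be a random length metric on $M$, inducing its topology, whose internal metric on $V$ is the one assigned to $h+f$. Then every fixed $x\in V$ is almost surely a confluence point. Moreover, for every $|\gamma|<\sqrt{2n}$, almost surely $\mu_g^{\gamma h}$-almost every point of $V$ is a confluence point.
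\end{theorem}

On a flat torus, the metric $D_h$ of Section~1 satisfies the hypothesis in every small ball. The theorem also applies on the round sphere and on admissible hyperbolic manifolds, however the metric is extended outside $V$.

\begin{proof}
Let $\mathcal P(x)$ be the property that infinitely many small dyadic annuli around $x$ are pinched, and that geodesics between small dyadic spheres around $x$ are unique. By the proof of Theorem~\ref{t:confluence}$(i)$, $\mathcal P(x)$ implies that $x$ is a confluence point.

The property involves only the internal metrics of those finite unions of rational balls in $V$ whose closure does not contain $x$. By locality, these countably many metrics are given by fixed measurable functions of the field. So $\mathcal P(x)$ is a measurable property of the pair $(h,x)$. By Proposition~\ref{p:many}$(i)$ with $\alpha=\gamma$, and by equivalence of laws, it holds almost surely for the pair $(h+\gamma k_g(x,\cdot),x)$, for each fixed $x\in V$. The case $\gamma=0$ is the first assertion. The second follows from \eqref{e:campbell}.
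\end{proof}

\begin{corollary}\label{c:frame}
In the setting of Theorem~\ref{t:manifold}, almost surely $\mu_g^{\gamma h}$-almost every $x\in V$ has the following two properties.
\begin{enumerate}[$(i)$]
\item No geodesic contains $x$ in its interior.
\item For all $y,y'\in M\setminus\{x\}$, the function $D(y,\cdot)-D(y',\cdot)$ is constant in a neighborhood of $x$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $x$ be a confluence point. The two halves of a geodesic through $x$ would share an initial segment, which is impossible. This gives $(i)$.

For $(ii)$, choose $R$ with $y,y'\notin B(x,R)$. Let $p$ be a common point of the geodesics from $B(x,r)$ to the complement of $B(x,R)$. Geodesics exist because $M$ is compact. So for all $z\in B(x,r)$ we have $D(y,z)=D(y,p)+D(p,z)$, and the same holds for $y'$.
\end{proof}

\section{Outlook: exceptional geodesics}

The failure probability in Proposition~\ref{p:close} is a small power of $\eps$, which comes from Lemma~\ref{l:ties}. This is too large for a union bound over the endpoints of $P$. Our method therefore does not decide whether any two geodesics which are sufficiently close to each other must merge, or whether the number of geodesics between two points is uniformly bounded. Both questions remain open for $n\ge3$.

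{\footnotesize
\begin{thebibliography}{99}

\bibitem{Ale} K.~S. Alexander. Geodesics, bigeodesics, and coalescence in first passage percolation in general dimension. \emph{Electron. J. Probab.} 28 (2023).

\bibitem{AKM} O.~Angel, B.~Kolesnik, G.~Miermont. Stability of geodesics in the Brownian map. \emph{Ann. Probab.} 45 (2017).

\bibitem{ABK} S.~Armstrong, A.~Bou-Rabee, T.~Kuusi. Anomalous scaling limit of a Brownian particle in a log-correlated potential. arXiv:2610.12335.

\bibitem{vdBK} J.~van den Berg, H.~Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{BG} F.~Bertacco, E.~Gwynne. Liouville Brownian motion and quantum cones in dimension $d>2$. arXiv:2501.15936.

\bibitem{BK} M.~Bhatia, K.~Kavvadias. Strong confluence of geodesics in Liouville quantum gravity. Preprint.

\bibitem{Bog} V.~I. Bogachev. \emph{Gaussian Measures}. Amer. Math. Soc., 1998.

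\bibitem{Cer} B.~Cercl\'e. Liouville conformal field theory on even-dimensional spheres. \emph{J. Math. Phys.} 63 (2022).

\bibitem{CG} A.~A. Contreras Hip, E.~Gwynne. A support theorem for exponential metrics of log-correlated Gaussian fields in arbitrary dimension. arXiv:2305.15588.

\bibitem{CZ} A.~A. Contreras Hip, Z.~Zhuang. Weak exponential metrics for high-dimensional log-correlated Gaussian fields. arXiv:2512.06292.

\bibitem{DHKS} L.~Dello Schiavo, R.~Herry, E.~Kopfer, K.-T. Sturm. Conformally invariant random fields, Liouville quantum gravity measures, and random Paneitz operators on Riemannian manifolds of even dimension. \emph{J. Lond. Math. Soc.} 110 (2024).

\bibitem{DEP} B.~Dembin, D.~Elboim, R.~Peled. Coalescence of geodesics and the BKS midpoint problem in planar first-passage percolation. \emph{Geom. Funct. Anal.} 34 (2024).

\bibitem{DDDF} J.~Ding, J.~Dub\'edat, A.~Dunlap, H.~Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132 (2020).

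\bibitem{DGc} J.~Ding, E.~Gwynne. Regularity and confluence of geodesics for the supercritical Liouville quantum gravity metric. \emph{Probab. Math. Phys.} 5 (2024).

\bibitem{DGu} J.~Ding, E.~Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. \emph{Proc. Lond. Math. Soc.} 126 (2023).

\bibitem{DGZ} J.~Ding, E.~Gwynne, Z.~Zhuang. Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension. arXiv:2310.03996.

\bibitem{DFGPS} J.~Dub\'edat, H.~Falconet, E.~Gwynne, J.~Pfeffer, X.~Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178 (2020).

\bibitem{DRSV} B.~Duplantier, R.~Rhodes, S.~Sheffield, V.~Vargas. Log-correlated Gaussian fields: an overview. In \emph{Geometry, Analysis and Probability}, Birkh\"auser, 2017.

\bibitem{GM20} E.~Gwynne, J.~Miller. Confluence of geodesics in Liouville quantum gravity for $\gamma\in(0,2)$. \emph{Ann. Probab.} 48 (2020).

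\bibitem{GM21} E.~Gwynne, J.~Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).

\bibitem{GPS} E.~Gwynne, J.~Pfeffer, S.~Sheffield. Geodesics and metric ball boundaries in Liouville quantum gravity. \emph{Probab. Theory Related Fields} 182 (2022).

\bibitem{LG} J.-F. Le Gall. Geodesics in large planar maps and in the Brownian map. \emph{Acta Math.} 205 (2010).

\bibitem{LN} C.~Licea, C.~M. Newman. Geodesics in two-dimensional first-passage percolation. \emph{Ann. Probab.} 24 (1996).

\bibitem{Rath} B.~R\'ath. A short proof of the phase transition for the vacant set of random interlacements. \emph{Electron. Commun. Probab.} 20 (2015).

\bibitem{Szn} A.-S. Sznitman. Decoupling inequalities and interlacement percolation on $G\times\Z$. \emph{Invent. Math.} 187 (2012).

\bibitem{Weg} F.~Wegner. Bounds on the density of states in disordered systems. \emph{Z. Phys. B} 44 (1981).

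\end{thebibliography}
}

\end{document}
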